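\documentclass[reqno,english]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm,enumerate,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\p}{\mathbf{p}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\fV}{\mathfrak{V}}
\newcommand{\lex}{\mathrm{lex}}
\DeclareMathOperator{\SPAN}{span}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Volume rigidity of cycles and exterior shifting of spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

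\begin{abstract}
Bulavka, Nevo and Peled showed that a $(d-1)$-complex is volume-rigid in $\R^{d-1}$ exactly when one particular face appears in a variant of its exterior shifting. We show that this test may be applied after filling in all minimal cycles, over all fields. It follows that every minimal cycle minus a facet is volume-rigid, which proves both of their conjectures. For closed manifolds we find the same face already in the ordinary exterior shifting. For spheres we prove the corresponding statement in all degrees, namely the exterior Kalai--Sarkaria conjecture. It holds, in characteristics $0$ and $2$, for every complex that embeds topologically in a sphere.
\end{abstract}
\maketitle

\section{Introduction}
Place the $n$ vertices of a $(d-1)$-dimensional simplicial complex $K$ at generic points of $\R^{d-1}$. Do the volumes of the facets of $K$ determine, locally, the volumes of all the other simplices on these points? Bulavka, Nevo and Peled~\cite{BNP22} translated this question into one about exterior algebraic shifting. They gave a positive answer for four surfaces, and conjectured it for all surfaces and for spheres of all dimensions. In this paper we strengthen their criterion, settle these conjectures, and prove the higher-degree statement about shifting of which the rigidity of spheres is a first case. Throughout, $n>d\ge3$.

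\medskip
\textbf{Volume rigidity.}
A map $\p=(\p_v)_{v\in V(K)}$ is \emph{generic} over a field if its coordinates are algebraically independent over that field, by default the prime field. For $\p:V(K)\to\R^{d-1}$ and a $d$-set $\sigma$, let $M_{\p,\sigma}$ be the square matrix with columns $(\p_v,1)$, $v\in\sigma$. The \emph{volume-rigidity matrix} $\fV(K,\p)$ has one column for each $(d-1)$-face $\sigma$, namely the gradient of $\det M_{\p,\sigma}$ with respect to $\p$. We define the trace of an affine map as that of its linear part. Every traceless affine map $T$ gives a vector $(T(\p_v))_v$ in the left kernel, so for generic $\p$
\begin{equation}\label{eq:maxrank}
\rank\fV(K,\p)\le (d-1)n-(d^2-d-1).
\end{equation}
The complex is \emph{volume-rigid} if equality holds.

\medskip
\textbf{Exterior shifting.}
Let $\LL$ be a field such that $\LL^n$ has a generic basis $f_1,\dots,f_n$, and let $\bigwedge K=\bigwedge\LL^n/(e_\sigma:\sigma\notin K)$. After rescaling the standard basis vectors $e_v$ we may assume that $f_1$ is the all-ones vector $\mathbf 1$. Put $f_\sigma=\bigwedge_{i\in\sigma}f_i$. For a partial order $<$ on sets of equal size, define
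\[
\Delta^{<}(K)=\{\sigma\subseteq[n]:\ f_\sigma\notin\SPAN\{f_\tau:\tau<\sigma\}\text{ in }\textstyle\bigwedge K\}.
\]
The lexicographic order gives Kalai's exterior shifting $\Delta^{\lex}(K)$, a shifted complex with the same face numbers as $K$; see~\cite{Kal02}. The componentwise order gives the complex $\Delta^p(K)\supseteq\Delta^{\lex}(K)$ of~\cite{BNP22}. The characteristic of $\LL$ is zero unless stated otherwise. Write $\sigma_0=\{1,3,4,\dots,d,n\}$. The main theorem of~\cite[Theorem 1.2]{BNP22} is the equivalence
\begin{equation}\label{eq:BNP}
K\text{ is volume-rigid}\iff\sigma_0\in\Delta^p(K).
\end{equation}

\subsection{Main results}
Our first result allows $K$ to be replaced, on the right-hand side of \eqref{eq:BNP}, by a larger complex defined through homology.

\begin{definition}
A pure complex $C$ is a \emph{minimal cycle} over a field $\F$ if its facets can be given nonzero coefficients in $\F$ so that their sum is a cycle and no proper nonempty subsum is a cycle. The \emph{cycle closure} $\widehat K$ is the smallest complex on $V(K)$ that contains $K$ and has the following property. If $C$ is a $(d-1)$-dimensional minimal cycle over some field, and all but at most one of its facets lie in $\widehat K$, then every $d$-subset of $V(C)$ lies in $\widehat K$.
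\end{definition}

\begin{theorem}\label{thm:closure}
For every $n$-vertex $(d-1)$-dimensional complex $K$ and generic $\p$, the matrices $\fV(K,\p)$ and $\fV(\widehat K,\p)$ have the same rank. In particular, $K$ is volume-rigid if and only if $\sigma_0\in\Delta^p(\widehat K)$.
\end{theorem}

If $K$ is a minimal cycle minus a facet then $\widehat K$ is complete, and there is no shifting left to compute. Connected closed manifolds, and more generally strongly connected closed pseudomanifolds, are minimal cycles over $\F_2$.

\begin{corollary}\label{cor:cycles}
Every $(d-1)$-dimensional minimal cycle over any field is volume-rigid, and stays so when any one facet is removed. This includes every triangulation of a connected closed $(d-1)$-manifold.
\end{corollary}

The cases of surfaces and of spheres are Conjectures 5.1 and 5.2 of~\cite{BNP22}. That paper also asks whether, for spheres, $\sigma_0$ lies in the smaller complex $\Delta^{\lex}$. For $d\ge4$ this condition is strictly stronger than volume rigidity (Remark~\ref{rem:strict}). We prove it for all closed manifolds.

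\begin{theorem}\label{thm:lex}
Let $K$ be an $n$-vertex $(d-1)$-dimensional minimal cycle over $\F_2$, and let $K'$ be $K$ with at most one facet removed. Then $\sigma_0\in\Delta^{\lex}(K')$ in characteristic $2$. The same holds in characteristic $0$ if $K$ triangulates a connected closed manifold, orientable or not, or is an orientable pseudomanifold.
\end{theorem}

For spheres this is one in a sequence of conjectured statements. Let $\Delta(d,n)$ be the pure complex whose facets are the $d$-sets $F\subseteq[n]$ such that, for every $k\ge0$,
\begin{equation}\label{eq:admissible}
k+1\notin F\ \Longrightarrow\ \{k+2,\dots,d-k+1\}\subseteq F.
\end{equation}
This is the shifting of the boundary of the cyclic $d$-polytope with $n$ vertices. Kalai and Sarkaria conjectured that it contains the shifting of every $n$-vertex complex embeddable in $S^{d-1}$; see~\cite{Kal91,Kal02,Mur10}. The shifting of a sphere has $n-d$ facets that contain $1$ but not $2$, so for spheres the case $k=1$ amounts to $\sigma_0\in\Delta^{\lex}(K)$. We prove all cases of the conjecture for exterior shifting.

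\begin{theorem}\label{thm:KS}
If an $n$-vertex complex $K$ embeds topologically in $S^{d-1}$, then $\Delta^{\lex}(K)\subseteq\Delta(d,n)$ in characteristics $0$ and $2$.
\end{theorem}

\begin{corollary}\label{cor:KS}
\leavevmode
\begin{enumerate}[(a)]
\item A shifted $(d-1)$-complex on $[n]$ is the exterior shifting of a triangulated $(d-1)$-sphere if and only if it is pure, has a symmetric $h$-vector, and is contained in $\Delta(d,n)$.
\item If $K$ embeds topologically in $\R^{2k}$, $k\ge1$, then its face numbers satisfy $f_k(K)\le(k+2)f_{k-1}(K)$.
\end{enumerate}
\end{corollary}

\subsection{Relation to previous works}
Volume rigidity was proved in~\cite{BNP22} for the $2$-sphere, a case that also follows from work of Whiteley (see~\cite{BS13}), and with computer help for the torus, the projective plane and the Klein bottle. The removal of a facet was handled there for the sphere and the torus. The conjecture for surfaces was raised again in~\cite{KN24} and in~\cite[Conjecture 6.3]{BNP25}, and the latter paper proves rigidity for random Delaunay triangulations with high probability. The papers~\cite{CJT25,LNPR25} treat a different problem, in which the simplices have smaller dimension than the ambient space.

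Corollary~\ref{cor:cycles} is the volume analog of Fogelsanger's theorem~\cite{Fog88} on graphs of minimal cycles. We borrow his idea of decomposing a contracted cycle, and Whiteley's idea~\cite{Whi90} of letting two vertices collide. As noted in~\cite[Section 5]{BNP22}, Fogelsanger's pieces contain new facets, whose volumes are not under control. We avoid these pieces by inducting on the dimension as well.

The exterior Kalai--Sarkaria conjecture was known for special spheres, notably the strongly edge decomposable ones, by Murai~\cite{Mur10}. His paper also anticipates Corollary~\ref{cor:KS}(a) and supplies its ``if'' part. For \emph{symmetric} shifting of spheres, the conjecture is the hard Lefschetz theorem of Adiprasito~\cite{Adi18} and Papadakis--Petrotou~\cite{PP20}; see also~\cite{APP21,KX23}. We do not use that theorem. Corollary~\ref{cor:KS}(b) is the Gr\"unbaum--Kalai--Sarkaria inequality, proved in~\cite{Adi18} for piecewise linear embeddings. Topological and piecewise linear embeddability of $k$-complexes in $\R^{2k}$ agree for $k\ne2$, so the case that appears to be new is that of $2$-complexes in $\R^4$.

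The proofs of Theorems~\ref{thm:lex} and~\ref{thm:KS} use the method of Papadakis and Petrotou~\cite{PP20}, who show that a quadratic form in characteristic $2$ is anisotropic by differentiating it. For face rings this was carried out on the moment curve in~\cite{AHKKS25}. For graphs, Crespo Ruiz and Santos~\cite{CS23} showed that bar-joint rigidity and its exterior counterpart agree on that curve. The plan of linking shifting to van Kampen's obstruction is due to Kalai and Sarkaria (see~\cite{Kal02}). Our link is the explicit cycle \eqref{eq:zeta}.

Section~\ref{sec:cycles} contains the proofs of Theorem~\ref{thm:closure} and Corollary~\ref{cor:cycles}. Theorem~\ref{thm:lex} is proved in Section~\ref{sec:lex}, and Theorem~\ref{thm:KS} and its corollary in Section~\ref{sec:embed}. Section~\ref{sec:open} lists some questions that remain.

\section{Volume rigidity and minimal cycles}\label{sec:cycles}

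\subsection*{Chains and their volumes}
Let $V$ be a finite ordered set. We view $\omega=\sum_\rho\omega(\rho)e_\rho\in\bigwedge^r\F^V$ as a simplicial chain. Its \emph{support} consists of the $r$-sets $\rho$ with $\omega(\rho)\ne0$, and $V(\omega)$ is their union. We use the bilinear form for which the $e_\rho$ are orthonormal, and define the contraction $\iota_g$ by $\langle\iota_g\omega,\eta\rangle=\langle\omega,g\wedge\eta\rangle$. The reduced boundary map is $\partial=\iota_{\mathbf 1}$. If $\eta$ does not involve $v$, then $\partial(e_v\wedge\eta)=\eta-e_v\wedge\partial\eta$ vanishes only for $\eta=0$. Thus
\begin{equation}\label{eq:cone}
\text{a cycle is zero if all the sets in its support share a vertex.}
\end{equation}

For $\gamma\in\bigwedge^r\F^V$, a field $\LL\supseteq\F$ and $\p:V\to\LL^r$, put
\[
\vol_\gamma(\p)=\sum_\rho\gamma(\rho)\det(\p_w:w\in\rho),
\]
and let $\vol'_\gamma(\p;z)$ be the derivative of this polynomial in the direction $z:V\to\LL^r$. Note that $\vol_\gamma(\p)$ is the image of $\gamma$ under the algebra map $e_w\mapsto\p_w$. Translating $\p$ by $t$ adds to it the wedge of $t$ with the image of $\partial\gamma$, and applying a linear map to $\p$ multiplies it by the determinant. Hence, if $\gamma$ is a cycle, $T$ is affine and $z_w=T(\p_w)$ on $V(\gamma)$, then
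\begin{equation}\label{eq:trace}
\vol'_\gamma(\p;z)=\tr(T)\vol_\gamma(\p).
\end{equation}

We will \emph{specialize} in the following sense. Suppose that a homogeneous linear system, with coefficients polynomial in $\p$ over $\F$, has a nonzero solution for some $\p$ generic over $\F$. Then the relevant minors vanish identically, so it has a nonzero solution for every $\p$ over every extension of $\F$.

\subsection*{Cycles made of affine bodies}
For the induction we replace the boundaries of the facets by arbitrary cycles, each moving affinely. Call a finite nonempty family of vectors \emph{minimal} if it sums to zero and no proper nonempty subfamily does. Every family with sum zero can be partitioned into minimal ones. In a minimal family with at least two members, no member is zero.

\begin{proposition}\label{prop:bodies}
Let $r\ge1$, let $(\gamma_i)_{i\in I}$ be a minimal family of cycles in $\bigwedge^r\F^V$, and let $\p:V\to\LL^r$ be generic over $\F$. Let $T_i:\LL^r\to\LL^r$, $i\in I$, be traceless affine maps that are \emph{compatible}, meaning that $T_i(\p_w)=T_j(\p_w)$ for all $w\in V(\gamma_i)\cap V(\gamma_j)$. Then all the $T_i$ are equal.
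\end{proposition}

\begin{proof}
We use induction on $r$, and for fixed $r$ on $|V|$. The induction hypothesis also applies when one vertex is at the origin and the others are generic, since a generic translate of such a configuration is generic.

If $r=1$, the $T_i$ are constants, and cycles with different constants have disjoint vertex sets. So the cycles with a given constant sum to zero, and minimality gives the claim.

Let $r\ge2$ and suppose that the $T_i$ are not all equal. Fix an index $1\in I$ and distinct vertices $u,v\in V(\gamma_1)$. Subtracting $T_1$ from all the maps, we get a nonzero compatible traceless family with $T_1=0$. Let $a$ be the last unit vector of $\LL^r$, and let $\pi:\LL^r\to\LL^{r-1}$ forget the last coordinate.

\smallskip
\emph{Step 1: collision.} Let $\varepsilon$ be a new variable. Specialize to $\p_v=0$ and $\p_u=\varepsilon a$, keeping the other points. We obtain a nonzero compatible traceless family over $\LL(\varepsilon)$ with $T_1=0$, again denoted $(T_i)$. Scale it so that its coefficients lie in $\LL[\varepsilon]$ and the maps $T_i^0=T_i|_{\varepsilon=0}$ are not all zero. For $w\in V(\gamma_i)$ write $z_w=T_i(\p_w)$. Since $T_1=0$, we have $z_u=z_v=0$.

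Let $\phi:\bigwedge\F^V\to\bigwedge\F^{V\setminus u}$ be the algebra map that sends $e_u$ to $e_v$ and fixes the other generators. It commutes with $\partial$, and each element of its kernel is $(e_u-e_v)\wedge\delta$ for a unique $\delta\in\bigwedge\F^{V\setminus u}$. At $\varepsilon=0$ the points $\p_u$ and $\p_v$ coincide, and the $T_i^0$ are compatible for the cycles $\phi(\gamma_i)$. Partition $(\phi(\gamma_i))_{i\in I}$ into minimal families. By induction on $|V|$, the map $T_i^0$ is the same throughout each of them.

Now partition $I$ into classes $P$ according to the value of $T_i^0$, and denote this value by $A_P$. The class $P_1$ of the index $1$ has $A_{P_1}=0$, so there are at least two classes. Each class is a union of the minimal families just chosen. Hence
\begin{equation}\label{eq:delta}
\sum_{i\in P}\gamma_i=(e_u-e_v)\wedge\delta_P,\qquad\delta_P\in\textstyle\bigwedge^{r-1}\F^{V\setminus u}.
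\end{equation}
By uniqueness, the $\delta_P$ are cycles and form a minimal family. In particular they are nonzero.

\smallskip
\emph{Step 2: the limiting equations.} If $\rho$ is in the support of $\delta_P$, then by \eqref{eq:delta} the set $\rho\cup\{u\}$ is in the support of some $\gamma_i$ with $i\in P$. Since $z_u=0$, it follows that $A_P$ is linear. It also follows that $A_P\p_w=z_w|_{\varepsilon=0}$ for $w\in V(\delta_P)$. We claim that the linear maps $A_P$ satisfy:
\begin{enumerate}[(i)]
\item $A_{P_1}=0$, and $\tr A_P=0$ for all $P$;
\item $A_P\p_w=A_Q\p_w$ for $w\in V(\delta_P)\cap V(\delta_Q)$;
\item $A_Pa=0$ if $v\in V(\delta_P)$;
\item $\vol'_{\delta_P}(\pi\p;\pi A_P\p)=0$ for all $P$.
\end{enumerate}
The first two are now clear. In the situation of (iii), some $V(\gamma_i)$ with $i\in P$ contains both $u$ and $v$. Then $T_i$ vanishes at $0$ and at $\varepsilon a$, hence at $a$. For (iv), combine \eqref{eq:trace} and \eqref{eq:delta} with $\p_u-\p_v=\varepsilon a$ and $z_u-z_v=0$ to get
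\[
0=\sum_{i\in P}\vol'_{\gamma_i}(\p;z)=\pm\varepsilon\vol'_{\delta_P}(\pi\p;\pi z).
\]
Divide by $\varepsilon$ and put $\varepsilon=0$.

\smallskip
\emph{Step 3: lowering the dimension.} Keep the cycles $\delta_P$ fixed. Then (i)--(iv) is a homogeneous linear system in $(A_P)$ that has a nonzero solution. Its coefficients are polynomials in the generic points $\p_w$, $w\ne u,v$. Specialize these points to $\p_w=(\y_w,1)$, with the $\y_w\in\LL^{r-1}$ generic, and put $\y_v=0$. Let $(A_P)$ now denote a nonzero solution of the specialized system.

Define affine maps of $\LL^{r-1}$ by $S_P(y)=\pi A_P(y,1)$. Then $S_P(\y_w)=\pi A_P\p_w$ for all $w\in V(\delta_P)$, where for $w=v$ we use (iii). So the $S_P$ are compatible by (ii), and $\tr(S_P)\vol_{\delta_P}(\y)=0$ by (iv) and \eqref{eq:trace}. By \eqref{eq:cone}, some set in the support of $\delta_P$ avoids $v$. The maximal minors of a generic matrix are linearly independent over $\F$, so $\vol_{\delta_P}(\y)\ne0$ and $S_P$ is traceless. By induction on $r$, every $S_P$ equals $S_{P_1}=0$.

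Thus $\pi A_P=0$. Since $\tr A_P=0$, we get $A_P(y,h)=\beta_P(y)\,a$ for a linear functional $\beta_P$. If the supports of $\delta_P$ and $\delta_Q$ share a set $\rho$ that avoids $v$, then $\beta_P=\beta_Q$ by (ii), because $(\y_w)_{w\in\rho}$ is a basis. Therefore every set in the support of the cycle
\[
\sum_{P:\,\beta_P=0}\delta_P=-\sum_{P:\,\beta_P\ne0}\delta_P
\]
contains $v$, and this cycle is zero by \eqref{eq:cone}. The left sum includes $P_1$, so by minimality it includes every class. Hence all the $A_P$ vanish, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cycles}]
Let $c=\sum c_\sigma e_\sigma$ exhibit $C$ as a minimal cycle over $\F$. Take $\p:V(C)\to\LL^{d-1}$ generic over $\F$, and let $z$ be in the left kernel of $\fV(C,\p)$. For each facet $\sigma$ there is a unique affine map $T_\sigma$ with $T_\sigma(\p_w)=z_w$ for $w\in\sigma$. We have $\det M_{\p,\sigma}=(-1)^{d-1}\vol_{\partial e_\sigma}(\p)$, so $T_\sigma$ is traceless by \eqref{eq:trace}. Proposition~\ref{prop:bodies}, applied to the family $(c_\sigma\partial e_\sigma)$, shows that all the $T_\sigma$ are equal. So the left kernel has dimension $d^2-d-1$.

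Since $\partial c=0$, the polynomial $\sum c_\sigma\det M_{\p,\sigma}$ is zero. Its gradient is a dependence that involves every column of $\fV(C,\p)$, so deleting one column does not change the rank. Finally, a minor that witnesses this rank is a polynomial with integer coefficients. It is nonzero over $\F$, hence nonzero at a generic real point.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:closure}]
The closure is reached in finitely many steps. Each step adds the $d$-subsets of $V(C)$, with their faces, for a minimal cycle $C$ of which at most one facet is missing. By Corollary~\ref{cor:cycles}, the columns of the facets of $C$ already present attain the bound \eqref{eq:maxrank} for the vertex set $V(C)$. So they span the added columns, and the rank does not change. The second assertion follows by applying \eqref{eq:BNP} to $\widehat K$.
\end{proof}

\section{Volume rigidity and $\Delta^{\lex}(\cdot)$}\label{sec:lex}

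\subsection*{Vandermonde determinants in characteristic two}
Attach a variable $x_v$ to each vertex $v$, including the auxiliary vertices introduced below. In the field $\F_2(x)$ of rational functions in these variables, put
\[
D(S)=\prod_{u<v\text{ in }S}(x_u+x_v),\qquad R(S,T)=\prod_{u\in S,\,v\in T}(x_u+x_v).
\]
If $S$ and $T$ meet then $R(S,T)=0$, and otherwise $D(S\cup T)=D(S)D(T)R(S,T)$. We omit braces around singletons. The operator $\nabla_\rho=\prod_{v\in\rho}\partial/\partial x_v$ commutes with multiplication by squares.

\begin{lemma}\label{lem:vandermonde}
Let $|\rho|=\lfloor|S|/2\rfloor$. Then $\nabla_\rho D(S)=D(\rho)^2D(S\setminus\rho)^2$ if $\rho\subseteq S$, and $\nabla_\rho D(S)=0$ otherwise.
\end{lemma}
\begin{proof}
The second case is clear. In the first, write $D(S)=\det(x_v^i)_{v\in S,\,0\le i<|S|}$. The operator differentiates the rows indexed by $\rho$. These rows become $0$ in the columns with $i$ even, and $x_v^{i-1}$ in the $|\rho|$ columns with $i$ odd. The resulting matrix is block triangular. Its diagonal blocks are the Vandermonde matrices of $(x_v^2)_{v\in\rho}$ and of $(x_v^2)_{v\in S\setminus\rho}$.
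\end{proof}

\subsection*{The face $\sigma_0$}
Put $g=f_1\wedge f_3\wedge\dots\wedge f_d$. The $d$-sets up to $\sigma_0$ in the lexicographic order are those containing $\{1,2\}$, followed by the $n-d$ sets $\{1,3,\dots,d,v\}$ with $v>d$. Consider the map
\begin{equation}\label{eq:psi}
\Psi:\LL^n\longrightarrow{\textstyle\bigwedge^d}K'\big/\big(f_1\wedge f_2\wedge{\textstyle\bigwedge^{d-2}}K'\big),\qquad m\longmapsto g\wedge m.
\end{equation}
It kills $f_1,\dots,f_d$. Since $\Delta^{\lex}(K')$ is shifted, it contains $\sigma_0$ if and only if $\Psi$ has rank $n-d$.

\begin{proof}[Proof of Theorem~\ref{thm:lex}]
Let $\sigma^*$ be the removed facet, or any facet if $K'=K$. Let $W=[n]\setminus\sigma^*$, and write $f_1=\mathbf 1$ and $f_2=(x_v)_v$. Under each of the hypotheses, the link of every vertex $v$ in $K$ carries a cycle $c^v$ over $\LL$ with coefficient $\pm1$ on each of its facets. For manifolds this holds because the links are integral homology spheres. For $v\in W$ define
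\[
\omega_v=e_v\wedge\sum_\rho\frac{c^v(\rho)}{\prod_{w\in\rho}(x_w-x_v)}\,e_\rho .
\]
This chain is supported on $K'$. Since $\partial c^v=0$, its contraction with $f_2-x_vf_1$ is zero. Hence $\omega_v$ is orthogonal to all multiples of $f_1\wedge f_2$, and defines a functional on the target of $\Psi$. It suffices to show that the $(n-d)\times(n-d)$ matrix $(\langle\omega_v,g\wedge e_w\rangle)_{v,w\in W}$ is nonsingular.

Its determinant is an integer polynomial divided by a product of differences $x_w-x_v$. So we may reduce modulo $2$ and choose $f_3,\dots,f_d$ freely. Let $Z$ be a set of $d-2$ auxiliary vertices, and take $(f_{i+3})_w=x_w^i/R(w,Z)$ for $0\le i\le d-3$. As $R(w,Z)$ is monic of degree $d-2$ in $x_w$, the coefficient of $e_\rho$ in $g$ is $D(\rho)/R(\rho,Z)$. Therefore $\langle\omega_v,g\wedge e_w\rangle=R(w,Z)N_{vw}$, where
\[
N_{vw}=\sum_{\sigma\ni v,w}\frac{D(\sigma)}{R(\sigma,Z)\,R(v,\sigma\setminus v)\,R(w,\sigma\setminus w)}
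\]
and $\sigma$ runs over facets of $K$.

Suppose that $Nh=0$ for some $h\in\F_2(x)^W$. Extend $h$ by zero to $\sigma^*$, and let $h[\sigma]=\sum_{v\in\sigma}h_v/R(v,\sigma\setminus v)$. Then
\[
0=D(Z)\,h^{\top}Nh=\sum_\sigma\left(\frac{h[\sigma]}{R(\sigma,Z)}\right)^2D(\sigma\cup Z).
\]
Apply $\nabla_\rho$ for a $(d-1)$-set $\rho\subseteq[n]$. Lemma~\ref{lem:vandermonde} applies because $|\sigma\cup Z|=2d-2$. For $\sigma=\rho\cup w$ we have $D(Z\cup w)/R(\sigma,Z)=D(Z)/R(\rho,Z)$, so
\[
0=\Bigg(\frac{D(\rho)D(Z)}{R(\rho,Z)}\sum_{\sigma\supset\rho}h[\sigma]\Bigg)^2 .
\]
Thus $\sum_\sigma h[\sigma]e_\sigma$ is a cycle, and $h[\sigma^*]=0$. By minimality, the boundaries of the facets other than $\sigma^*$ are independent over $\F_2$, hence over $\F_2(x)$. So $h[\sigma]=0$ for every facet $\sigma$.

Consequently, if $h$ vanishes on $d-1$ vertices of a facet, it vanishes on the last one too. Any two facets of a minimal cycle are joined by a sequence of facets in which consecutive ones share $d-1$ vertices. Starting from $\sigma^*$, we conclude that $h=0$.
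\end{proof}

\begin{remark}\label{rem:strict}
For $d\ge4$, one cannot replace $\Delta^p$ by $\Delta^{\lex}$ in \eqref{eq:BNP} for arbitrary complexes. Add to a large complete $(d-1)$-complex a vertex $w$ and $d-1$ facets that pairwise meet exactly in $w$. The result is volume-rigid, since the $d-1$ hyperplanes opposite to $w$ have independent normals. Each new facet $\sigma$ contains a $(d-2)$-set $\eta$ that lies in no other facet, so $e_\sigma$ is a multiple of $f_1\wedge f_2\wedge e_\eta$ in the exterior face ring. Hence the map \eqref{eq:psi} kills $e_w$ as well as $f_1,\dots,f_d$, and its rank is less than $n-d$.
\end{remark}

\section{Exterior shifting and embeddability}\label{sec:embed}
In this section chains have coefficients in $\LL=\F_2(x)$. Write $x^i$ for the vector $(x_v^i)_{v\in V}$, and let $U_k(V)\subseteq\LL^V$ be the orthogonal complement of $x^0,\dots,x^k$. Suppose that $|V|>k$. Completing these vectors to a basis and passing to the dual basis shows that
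\begin{equation}\label{eq:U}
{\textstyle\bigwedge^j}U_k(V)=\{\omega\in{\textstyle\bigwedge^j}\LL^V:\ \iota_{x^i}\omega=0\text{ for }0\le i\le k\}=\iota_{x^0\wedge\dots\wedge x^k}\big({\textstyle\bigwedge^{j+k+1}}\LL^V\big).
\end{equation}
We first treat the middle dimension, and then reduce Theorem~\ref{thm:KS} to that case.

\begin{proposition}\label{prop:middle}
Let $j\ge2$, and let $X$ be a complex on $V$ that embeds topologically in $\R^{2j-2}$. Then no nonzero element of $\bigwedge^jU_j(V)$ is supported on $X$.
\end{proposition}

\subsection*{The obstruction to embedding}
Let $\Diamond$ be the boundary of the cross-polytope on $V$. Its faces are the ordered pairs $(\rho,\tau)$ of disjoint subsets of $V$, and it has the free involution $t(\rho,\tau)=(\tau,\rho)$. The \emph{deleted join} of $X$ is the subcomplex of pairs with $\rho,\tau\in X$. For $S=\{v_1<v_2<\cdots\}$ put $S_o=\{v_1,v_3,\dots\}$ and $S_e=S\setminus S_o$. Let $\alpha_\ell$ be the cochain that equals $1$ on the faces $(S_o,S_e)$ with $|S|=\ell$, and $0$ on all others. The next lemma is a standard form of the mod $2$ van Kampen obstruction, and its first part is Ky Fan's parity count~\cite{Fan52}.

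\begin{lemma}\label{lem:fan}
\leavevmode
\begin{enumerate}[(a)]
\item For $\ell\ge1$, the coboundary of $\alpha_\ell$ is $\alpha_{\ell+1}+t\alpha_{\ell+1}$.
\item If $X$ embeds in $\R^{2j-2}$, then $\alpha_{2j}$ vanishes on every $t$-invariant $(2j-1)$-cycle of the deleted join of $X$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Read a face $(\rho,\tau)$ with $\ell+1$ vertices as a word in the order of $V$, with $+$ on $\rho$ and $-$ on $\tau$. Count the letters whose deletion leaves the alternating word that starts with $+$. An alternating word has exactly one such letter. Any other word has two equal adjacent letters. One of these two must be deleted, and both choices give the same word, so the count is $0$ or $2$.

(b) Let $Y$ be the deleted join, and let $w\in H^1(Y/t)$ be the class of the double cover $Y\to Y/t$. Let $\bar\alpha_\ell$ be the transfer of $\alpha_\ell$ to $Y/t$, so that its pullback is $\alpha_\ell+t\alpha_\ell$. The connecting map of the transfer sequence $0\to C^*(Y/t)\to C^*(Y)\to C^*(Y/t)\to0$ is multiplication by $w$. Since $\bar\alpha_1=1$, part (a) shows that $\bar\alpha_\ell$ represents $w^{\ell-1}$.

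An embedding $\varphi$ gives an antipodal map $Y\to\R^{2j-1}\setminus\{0\}$, namely
\[
sa\oplus(1-s)b\longmapsto\big(2s-1,\ s\varphi(a)-(1-s)\varphi(b)\big).
\]
So $w$ is pulled back from $\R P^{2j-2}$, and $w^{2j-1}=0$. An invariant cycle $\zeta$ is the transfer of a cycle $\bar\zeta$ of $Y/t$, and $\alpha_{2j}(\zeta)=\bar\alpha_{2j}(\bar\zeta)=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:middle}]
We may assume that $|V|>j$, as otherwise $U_j(V)=0$. For $\omega,\omega'\in\bigwedge^jU_j(V)$, define a chain of $\Diamond$ by
\begin{equation}\label{eq:zeta}
\zeta(\omega,\omega')=\sum_{\substack{|\rho|=|\tau|=j\\ \rho\cap\tau=\emptyset}}\omega(\rho)\,\omega'(\tau)\,R(\rho,\tau)\cdot(\rho,\tau).
\end{equation}

First, this chain is a cycle. Let $(\eta,\tau)$ be a face with $|\eta|=j-1$ and $|\tau|=j$. Since $R(v,\tau)=0$ for $v\in\tau$, the coefficient of this face in the boundary is
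\[
\omega'(\tau)R(\eta,\tau)\sum_{v\notin\eta}\omega(\eta\cup v)R(v,\tau).
\]
The vector $(R(v,\tau))_{v\in V}$ is a linear combination of $x^0,\dots,x^j$, so the sum vanishes by \eqref{eq:U}. The faces $(\tau,\eta)$ are treated symmetrically.

Second, put $Q(\omega)=\alpha_{2j}(\zeta(\omega,\omega))$. Since $\zeta(\omega',\omega)=t\zeta(\omega,\omega')$, we have
\[
Q(\omega+\omega')-Q(\omega)-Q(\omega')=(\alpha_{2j}+t\alpha_{2j})\big(\zeta(\omega,\omega')\big).
\]
By Lemma~\ref{lem:fan}(a) the right side is the value of a coboundary on a cycle, so it is zero. Hence $Q(\sum\lambda_i\omega_i)=\sum\lambda_i^2Q(\omega_i)$.

Third, we evaluate $Q$ on generators. By \eqref{eq:U}, the space $\bigwedge^jU_j(V)$ is spanned by the chains
\[
\omega_S=\iota_{x^0\wedge\dots\wedge x^j}\,e_S=\sum_{\rho\subset S,\ |\rho|=j}D(S\setminus\rho)\,e_\rho,\qquad|S|=2j+1.
\]
The sum defining $Q(\omega_S)$ has one term for each $v\in S$, with $\rho=(S\setminus v)_o$ and $\tau=(S\setminus v)_e$. This term is $D(\tau\cup v)D(\rho\cup v)R(\rho,\tau)=D(S)$. As $|S|$ is odd, $Q(\omega_S)=D(S)$.

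Now write $\omega=\sum\lambda_S\omega_S$, so that $Q(\omega)=\sum\lambda_S^2D(S)$. For every $j$-set $\rho$, Lemma~\ref{lem:vandermonde} gives
\begin{equation}\label{eq:anisotropy}
\nabla_\rho Q(\omega)=\sum_{S\supset\rho}\lambda_S^2D(\rho)^2D(S\setminus\rho)^2=D(\rho)^2\,\omega(\rho)^2 .
\end{equation}
If $\omega$ is supported on $X$, then $\zeta(\omega,\omega)$ is an invariant cycle of the deleted join of $X$. So $Q(\omega)=0$ by Lemma~\ref{lem:fan}(b), and $\omega=0$ by \eqref{eq:anisotropy}.
\end{proof}

\subsection*{From the middle dimension to all dimensions}
We now join $K$ with the boundary of a simplex. This parallels the reduction of the strong Lefschetz property to the weak one by tensoring with a truncated polynomial ring, as in~\cite{HW03}.

\begin{lemma}\label{lem:lefschetz}
Let $K$ be a complex on $V=[n]$ that embeds in $S^{d-1}$, and let $0\le2k<d$. For a generic basis in characteristic $0$ or $2$,
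\[
{\textstyle\bigwedge^{d-k}}K=\sum_{i=1}^{k+1}f_i\wedge{\textstyle\bigwedge^{d-k-1}}K\ +\ f_{k+2}\wedge\dots\wedge f_{d-k+1}\wedge{\textstyle\bigwedge^{k}}K .
\]
\end{lemma}
\begin{proof}
The claim is that a certain matrix, whose entries are integer polynomials in the coordinates of the $f_i$, is surjective. So it suffices to verify it for one choice of vectors over $\F_2(x)$. Put $j=d-k\ge2$ and $m=d-2k\ge1$, and let $Z$ be a set of $m$ auxiliary vertices. Take $x^0,\dots,x^k$ for $f_1,\dots,f_{k+1}$. For $f_{k+2},\dots,f_{d-k+1}$ take the vectors $g_s=(1/(x_v+x_s))_{v\in V}$, $s\in Z$, and let $g_Z$ be their wedge. By duality and \eqref{eq:U}, we must show that a chain $\omega\in\bigwedge^jU_k(V)$ is zero if it is supported on $K$ and satisfies $\iota_{g_Z}\omega=0$.

Define an injective linear map $\Phi:\LL^V\to\LL^{V\cup Z}$ by
\[
\Phi(e_v)=\sum_{w\in Z\cup v}\frac{e_w}{R(w,(Z\cup v)\setminus w)},
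\]
and extend it to the exterior algebras. The number $\langle x^i,\Phi(e_v)\rangle$ is the divided difference of the $i$-th power function at the $m+1$ nodes $x_w$, $w\in Z\cup v$. It is zero for $i<m$, and otherwise it is the complete homogeneous symmetric polynomial of degree $i-m$ in these nodes. For $i\le j=k+m$ it is thus a polynomial of degree at most $k$ in $x_v$, with coefficients independent of $v$. Hence $\Phi$ maps $U_k(V)$ into $U_j(V\cup Z)$, and $\Phi(\omega)\in\bigwedge^jU_j(V\cup Z)$.

Every set in the support of $\Phi(\omega)$ meets $V$ in a face of $K$. For $s\in Z$, the adjoint of $\Phi$ sends $e_s$ to $g_s/R(s,Z\setminus s)$. So $\iota_{e_Z}\Phi(\omega)$ is a multiple of $\Phi(\iota_{g_Z}\omega)=0$, which means that no set in the support contains $Z$. Thus $\Phi(\omega)$ is supported on the $(j-1)$-skeleton $X$ of $K*\partial Z$, where $\partial Z$ is the complex of proper subsets of $Z$.

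This join embeds in $S^{d-1}*S^{m-2}=S^{2j-2}$. Since $\dim X<2j-2$, the image of $X$ misses a point, and $X$ embeds in $\R^{2j-2}$. Proposition~\ref{prop:middle} gives $\Phi(\omega)=0$, so $\omega=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:KS}]
Let $0\le2k<d$. The $(d-k)$-sets $\tau$ that meet $[k+1]$ or contain $\{k+2,\dots,d-k+1\}$ form an initial segment of the lexicographic order. By Lemma~\ref{lem:lefschetz}, the corresponding $f_\tau$ span $\bigwedge^{d-k}K$. Hence
\begin{equation}\label{eq:star}
\text{every $(d-k)$-set in $\Delta^{\lex}(K)$ that avoids $[k+1]$ contains $\{k+2,\dots,d-k+1\}$.}
\end{equation}

Let $\tau\in\Delta^{\lex}(K)$. Then $|\tau|\le d$, as $\dim K\le d-1$. Enlarge $\tau$ to a $d$-set $F$ by adding the smallest missing elements. The intervals in \eqref{eq:admissible} are nested, so it suffices to check that condition for the least $k$ with $k+1\notin F$. If $2k\ge d$, the interval is empty. Otherwise $F\setminus[k]$ is a $(d-k)$-subset of $\tau$ that avoids $[k+1]$, and \eqref{eq:star} applies. So $F$, and with it $\tau$, lies in $\Delta(d,n)$.
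\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:KS}]
(a) The shifting of a sphere is pure and has a symmetric $h$-vector (see~\cite{Kal02,Mur10}), and it lies in $\Delta(d,n)$ by Theorem~\ref{thm:KS}. Conversely, Murai~\cite{Mur10} proved that every shifted complex with these three properties is the exterior shifting of a squeezed sphere.

(b) Take $j=k+1$ in Proposition~\ref{prop:middle}. It says that $\omega\mapsto(\iota_{x^i}\omega)_{0\le i\le k+1}$ maps the $k$-chains of $K$ injectively to $(k+2)$-tuples of $(k-1)$-chains of $K$.
\end{proof}

\section{Concluding remarks}\label{sec:open}
Proposition~\ref{prop:bodies} holds over every field, whereas Sections~\ref{sec:lex} and~\ref{sec:embed} reach characteristic $0$ only through characteristic $2$.

\begin{problem}
Does Theorem~\ref{thm:KS} hold in odd characteristic? Does every minimal cycle over a field $\F$ satisfy $\sigma_0\in\Delta^{\lex}$ in the characteristic of $\F$?
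\end{problem}

Theorem~\ref{thm:closure} shows that minimal cycles over every field constrain the volume-rigidity matroid. It does not describe this matroid combinatorially, and that problem, posed in~\cite[Problem 5.3]{BNP22}, is not solved here.

Finally, Theorem~\ref{thm:lex} applies to all closed manifolds but concerns only one degree, while Theorem~\ref{thm:KS} covers all degrees but requires an embedding in a sphere.

\begin{problem}
For a complex $K$ that embeds topologically in a closed $(d-1)$-manifold $M$, find sharp bounds, in terms of $M$, on the number of faces of $\Delta^{\lex}(K)$ outside $\Delta(d,n)$.
\end{problem}

\end{document}
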